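# Non-vanishing of Poincaré series up to an almost exponential index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rankin proved in 1980 that the Poincaré series of large weight $k$ and index $m$ is nonzero for $m\le k^{2-\varepsilon}$. We extend the range to $m\le\exp(ck/\log\log\log k)$, uniformly in the level and the character. For trivial character we also show that, for every $X$, the series vanishes for at most $Xe^{-k/\log k}$ indices $m\le X$. The proof attaches a form of negative weight to a vanishing series, by means of Knopp's supplementary function, and studies constant terms modulo many primes. The method also applies to linear independence and to central $L$-values.

## 1. Introduction

Let $k\ge3$, and let $\chi$ be a Dirichlet character modulo $N$ with $\chi(-1)=(-1)^k$. For $m\ge1$ put
$$P_{k,m,\chi}(z)=\sum_{\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_\infty\backslash\Gamma_0(N)}\bar\chi(d)(cz+d)^{-k}e^{2\pi im\gamma z},$$
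where $\Gamma_\infty$ is the stabilizer of $\infty$. We write $P_{k,m}$ when $N=1$. For a cusp form $f=\sum a_f(n)q^n\in S_k(N,\chi)$, with $q=e^{2\pi iz}$, we have
$$\langle f,P_{k,m,\chi}\rangle=\frac{(k-2)!}{(4\pi m)^{k-1}}\,a_f(m).\tag{1}$$
The problem of deciding which of these series vanish identically goes back to Poincaré. The statement that no $P_{12,m}$ vanishes is Lehmer's conjecture $\tau(m)\neq0$.

### Previous results

- Rankin [15] proved that $P_{k,m}\not\equiv0$ for large $k$ and $m\le k^2\exp(-B\log k/\log\log k)$. Mozzochi [13] extended this to $\Gamma_0(N)$.
- Kimmel [10] enlarged the range to $m\le (k-1)^2/16\pi^2$, with analogues for squarefree level. To my knowledge this is the best range valid for every large weight.
- Carmichael and Kimmel [2] went further on average, improving on Das and Ganguly [6]. In level one they treat almost all even $k\in(K,2K)$ when $m\le K^{3-\varepsilon}$, and almost all $m\in(M,2M)$ when $M\le k^{5/2-\varepsilon}$. For fixed large weight and level, [6] gives non-vanishing for a positive proportion of the indices.

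Carmichael and Kimmel ask whether non-vanishing persists beyond $m=k^2$. They describe that range as out of reach for individual series.

### New results

We answer this question affirmatively. Write $\log_3k=\log\log\log k$. The constants $c_1,c_2,\dots$ are positive and absolute, and "large" means larger than an absolute constant.

**Theorem A.** For every large $k$, every $N$, and every $\chi$ modulo $N$ with $\chi(-1)=(-1)^k$,
$$P_{k,m,\chi}\not\equiv0\qquad\text{for all }\ 1\le m\le\exp(c_1k/\log_3k).$$

The second theorem has no restriction on the size of the index.

**Theorem B.** Let $k$ be large and even, and let $\chi$ be the trivial character of any level. For every $X\ge1$,
$$\#\{m\le X: P_{k,m,\chi}\equiv0\}\le Xe^{-k/\log k}.$$

This bound is summable in $k$. So for each $\varepsilon>0$ there is a $K$ such that every $m$ outside a set of upper density less than $\varepsilon$ satisfies $P_{k,m}\not\equiv0$ for all even $k\ge K$ simultaneously.

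**Theorem C.** Let $k$ and $\chi$ be as in Theorem B. If $M\ge2$ and $r\log M\le c_2k^{1/4}$, then any $r$ series $P_{k,m,\chi}$ with distinct indices $m\le M$ are linearly independent.

**Theorem D.** Let $\lambda$ be a large integer. Let $D$ be a fundamental discriminant with $0<(-1)^\lambda D\le e^{\sqrt\lambda/4}$, and let $\chi_D$ be its quadratic character. Then some Hecke eigenform $f\in S_{2\lambda}(\mathrm{SL}_2(\mathbb Z))$ has nonzero central value $L(f\otimes\chi_D,\lambda)$.

For a fixed set of indices, linear independence was known in all sufficiently large weights, even for Siegel modular forms [5]. In Theorem C the weight need only be a power of the logarithm of the indices. Likewise, the earlier results of the type of Theorem D that I know require the weight to exceed a power of $|D|$; see for example [14].

We do not prove non-vanishing for all $m$ in a fixed weight, and in particular we do not prove Lehmer's conjecture.

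### Method

Our first step resembles a construction of Choi, Kim and Lim [3]. They realize the Eichler integral of Knopp's supplementary function [8, 9] as the holomorphic part of a harmonic Maass form, and they keep exact track of constant terms. If $P_{k,m,\chi}$ vanishes, this Eichler integral is itself modular, of weight $2-k$ and with principal part $q^{-m}$ (see also Rhoades [16]).

We raise its weight by a lift of the theta operator modulo a prime $\ell$, which comes from the theory of Serre and Swinnerton-Dyer [17]. A constant-term identity then forces $\ell$ to divide a divisor sum of $m$. For many primes $\ell<k$ this divisor sum can be replaced by one and the same nonzero algebraic integer of size $O(m^3)$. Hence $m$ must be very large.

Congruences were used by Lehmer in weight 12. Böcherer and Das [1] used them to prove linear independence of a fixed set of Poincaré series for weights in certain arithmetic progressions.

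**Notation.** The letters $p$ and $\ell$ denote primes. We write $y=\operatorname{Im}z$, $\theta=q\,\frac{d}{dq}$, and $(F|_\kappa\gamma)(z)=(cz+d)^{-\kappa}F(\gamma z)$. Let $\psi$ be the primitive character inducing $\chi$, and put
$$\sigma_{j,\psi}(n)=\sum_{d\mid n}\psi(n/d)\,d^{\,j}.$$
We omit $\psi$ when it is trivial. Divisibility is understood in the ring of algebraic integers.

## 2. Supplementary functions and constant terms

Let $M^\sharp_\kappa$ be the space of weakly holomorphic forms of weight $\kappa$ and character $\bar\chi$ on $\Gamma_0(N)$ that are holomorphic at every cusp other than $\infty$. The following lemma is known [3, 9, 16]. We include a proof.

**Lemma 1.** Suppose that $\sum_m\alpha_m m^{k-1}P_{k,m,\chi}\equiv0$, where the sum is finite and $\alpha_m\in\mathbb Z$. Then there is $F\in M^\sharp_{2-k}$ with $F=\sum_m\alpha_mq^{-m}+O(1)$ at $\infty$.

*Proof.* Put
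$$\phi_m(z)=\frac{q^{-m}}{(k-2)!}\int_0^{4\pi my}t^{k-2}e^{-t}\,dt,\qquad \mathcal F_m=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N)}\chi(d)\,\phi_m|_{2-k}\gamma .$$
We have $\phi_m=O(y^{k-1})$ as $y\to0$, and $\phi_m-q^{-m}\to0$ as $y\to\infty$. A term with $\operatorname{Im}\gamma z\le1$ is therefore $O_{k,m}(y^{k-1}|cz+d|^{-k})$. So the series converges locally uniformly, as do its first derivatives. It transforms with weight $2-k$ and character $\bar\chi$.

For $y\ge1$,
$$\sum_{c\ge1}\sum_{d\in\mathbb Z}y^{k-1}|cz+d|^{-k}\ll\sum_{c\geq1}c^{1-k}\ll1 .$$
Hence $\mathcal F_m-q^{-m}$ is bounded as $y\to\infty$. For $\delta\in\mathrm{SL}_2(\mathbb Z)\setminus\Gamma_0(N)$, every term of $\mathcal F_m|_{2-k}\delta$ has $c\ne0$, so this function is also bounded as $y\to\infty$.

The antilinear operator $\xi F=2iy^{2-k}\,\overline{\partial F/\partial\bar z}$ intertwines $|_{2-k}$ with $|_k$. Direct differentiation gives $\xi\phi_m=(4\pi m)^{k-1}q^m/(k-2)!$. Thus
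$$\xi\mathcal F_m=\frac{(4\pi m)^{k-1}}{(k-2)!}P_{k,m,\chi}.$$
It follows that $F=\sum\alpha_m\mathcal F_m$ is holomorphic on the upper half-plane. ∎

In the language of [3], the series $P_{k,-m,\bar\chi}$ is the supplementary function of $P_{k,m,\chi}$. The holomorphic part of $\mathcal F_m$ is a multiple of its Eichler integral, with the correct constant term.

For $w\ge3$ with $w\equiv k\pmod 2$ there is an Eisenstein series
$$G_w=\beta_w+\sum_{n\ge1}\sigma_{w-1,\psi}(n)q^n\in M_w(N,\chi),$$
where $\beta_w=-B_w/2w$ if $\psi$ is trivial and $\beta_w=0$ otherwise [7, §4.5]. By the classical theorem of von Staudt and Kummer, $\beta_w\in\mathbb Z_{(\ell)}$ whenever $\ell$ is odd and $\ell-1\nmid w$.

**Lemma 2.** If $H=\sum h(n)q^n\in M^\sharp_{2-w}$ vanishes at every cusp other than $\infty$, then
$$\beta_wh(0)+\sum_{n\ge1}h(-n)\sigma_{w-1,\psi}(n)=0 .$$

*Proof.* The meromorphic differential $2\pi i\,HG_w\,dz$ on $X_0(N)$ has no pole except possibly at $\infty$. Its residue there is the displayed expression, which therefore vanishes. ∎

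## 3. Descent modulo $\ell$

Call a pair $(\ell,b)$ *admissible* if $\ell\ge5$ is prime, $b\ge1$ is an integer, and
$$b(\ell+1)\le k-3,\qquad \ell-1\nmid k-2b .$$

**Proposition 3.** Under the hypothesis of Lemma 1, every admissible pair $(\ell,b)$ satisfies
$$\sum_m\alpha_m\,m^b\,\sigma_{k-1-2b,\psi}(m)\equiv0\pmod\ell .$$

*Proof.* Let $E=E_{\ell-1}$ be the level one Eisenstein series of weight $\ell-1$ with constant term 1. By the von Staudt–Clausen theorem, $E\in1+\ell q\,\mathbb Z_{(\ell)}[[q]]$. Consider the first Rankin–Cohen bracket
$$\Theta_\kappa H=\kappa H\,\theta E-(\ell-1)E\,\theta H .\tag{2}$$
It has three properties.

(a) For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ we have $(\Theta_\kappa H)|_{\kappa+\ell+1}\gamma=\Theta_\kappa(H|_\kappa\gamma)$. Indeed,
$$\theta(H|_\kappa\gamma)=(\theta H)|_{\kappa+2}\gamma-\frac{\kappa c}{2\pi i(cz+d)}H|_\kappa\gamma,$$
and the extra terms coming from $H$ and from $E$ cancel in (2).

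(b) It sends a series in nonnegative, possibly fractional, powers of $q$ to a series in positive powers of $q$.

(c) It preserves $\mathbb Z_{(\ell)}((q))$, and on this ring it is congruent to $\theta$ modulo $\ell$.

Take $F$ from Lemma 1. Apply the operator $b$ times, each time with the current weight, and call the result $H=\Theta^bF=\sum h(n)q^n$. Put $w=k-b(\ell+1)$, so that $w\ge3$ and $w\equiv k\pmod2$. By (a) and (b), $H$ lies in $M^\sharp_{2-w}$ and vanishes at every cusp other than $\infty$.

By (b) and linearity,
$$H=\Theta^b\Big(\sum_m\alpha_mq^{-m}\Big)+O(q).$$
In particular we need no integrality of the other coefficients of $F$, and $\ell$ may divide $N$. By (c), the coefficients $h(-n)$ with $n\ge0$ lie in $\mathbb Z_{(\ell)}$, and
$$h(0)\equiv0,\qquad h(-n)\equiv(-n)^b\alpha_n\quad(n\geq1)\pmod\ell .$$

Since $w\equiv k-2b\not\equiv0\pmod{\ell-1}$, we have $\beta_w\in\mathbb Z_{(\ell)}$. Lemma 2 now gives
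$$\sum_m\alpha_mm^b\sigma_{w-1,\psi}(m)\equiv0\pmod\ell.$$
Finally, the exponents $w-1$ and $k-1-2b$ are positive and congruent modulo $\ell-1$. ∎

For $k=12$, $N=1$, $b=1$ and the relation $m^{11}P_{12,m}=\tau(m)P_{12,1}$, this recovers the classical congruences $\tau(m)\equiv m\sigma_9(m)$ modulo 5 and 7.

For small $b$ the divisor sum in Proposition 3 has size about $m^k$, which is too large to be useful directly. The next lemma lowers the exponent.

**Lemma 4.** Let $j\ge1$ and $g=\gcd(j,\ell-1)$. Then $\sigma_{g,\psi}(m)\neq0$. If $\ell\mid\sigma_{j,\psi}(m)$, then $\ell\mid\sigma_{g,\psi}(m)$.

*Proof.* For every $s\ge1$,
$$\sigma_{s,\psi}(m)=\prod_{p^a\|m}\ \prod_{\substack{\zeta^{a+1}=1\\ \zeta\ne1}}\big(p^s-\zeta\psi(p)\big).\tag{3}$$
No factor is zero, which proves the first claim.

Choose a multiple $n$ of $\ell-1$ such that every nonzero $\eta=\zeta\psi(p)$ in (3) is an $n$-th root of unity. The integer $j/g$ is a unit modulo $(\ell-1)/g$, and its inverse lifts to a unit modulo $n$. So there is $u\ge1$ with $\gcd(u,n)=1$ and $ju\equiv g\pmod{\ell-1}$. Let $\rho$ be the automorphism $\zeta_n\mapsto\zeta_n^u$ of $\mathbb Z[\zeta_n]$.

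Each factor $p^j-\eta$ divides $p^{ju}-\eta^u$, and
$$p^{ju}-\eta^u\equiv p^g-\rho(\eta)\pmod\ell .$$
This also holds when $p=\ell$ or $\eta=0$. Multiplying over all factors shows that $\rho(\sigma_{g,\psi}(m))$ lies in the ideal $(\ell,\sigma_{j,\psi}(m))$ of $\mathbb Z[\zeta_n]$. By hypothesis this ideal is $(\ell)$. Now apply $\rho^{-1}$. ∎

**Corollary 5.** If $P_{k,m,\chi}\equiv0$ and $(\ell,b)$ is admissible, then
$$\ell\mid m\,\sigma_{g,\psi}(m),\qquad\text{where } g=\gcd(k-1-2b,\ \ell-1).$$

*Proof.* If $\ell\nmid m$, Proposition 3 gives $\ell\mid\sigma_{k-1-2b,\psi}(m)$. Apply Lemma 4. ∎

**Example.** Take $k=100$, $N=1$ and $b=1$. Every prime $5\le\ell\le89$ gives an admissible pair with $g=1$. The product of these primes exceeds $3.9\cdot10^{33}$. For $m\le10^{16}$ we have $m\sigma_1(m)\le m^2(1+\log m)<3.8\cdot10^{33}$. So $P_{100,m}\not\equiv0$ for all $m\le10^{16}$. For comparison, $99^2/16\pi^2$ is about 62.

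## 4. Proof of Theorem A

We need a small $b$ for which $\gcd(k-1-2b,\ell-1)$ is at most 2 for many primes $\ell$.

**Lemma 6.** For every large $k$ there are an integer $b$ and a set $\mathcal L$ of primes with
$$\#\mathcal L\ge \frac{c_3k}{\log k\,\log_3k},\qquad \min\mathcal L\ge\frac{c_3k}{\log_3k},$$
such that for each $\ell\in\mathcal L$ the pair $(\ell,b)$ is admissible and
$$\gcd(k-1-2b,\ell-1)=\gcd(k-1,2).$$

*Proof.* Let $Q=3\cdot5\cdot7\cdots19$ be the product of the odd primes below 20, and let $J=\lceil40\log_3k\rceil$. Choose $b_0\in[1,Q]$ with $k-1-2b_0\equiv1\pmod Q$. For $0\le t<J$ put
$$j_t=k-1-2(b_0+Qt).$$
These integers are positive when $k$ is large.

An odd prime $p$ dividing some $j_t$ is at least 23, and it divides at most $J/p+1$ of them. The product of the $j_t$ has at most $2J\log k$ prime factors. By Mertens' theorem, the sum of $1/(p-1)$ over these primes is at most $\log_3k+O(1)$. Therefore
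$$\frac1J\sum_{t}\sum_{\substack{p\mid j_t\\p>2}}\frac1{p-1}\le\sum_{p\ge23}\frac1{p(p-1)}+\frac{\log_3k+O(1)}J\le\frac1{22}+\frac1{40}+o(1)<\frac1{12}.$$
So there is $b\in[1,QJ]$ such that $j=k-1-2b$ satisfies
$$\sum_{p\mid j,\ p>2}\frac1{p-1}<\frac1{12}.$$

Put $x=k/(2QJ)$. There are $(\frac9{20}+o(1))x/\log x$ primes $\ell\equiv3\pmod4$ in $(x/10,x]$, and all of them satisfy $b(\ell+1)\le k-3$. We discard three kinds.

1. Those with $\ell\equiv1\pmod p$ for an odd prime $p\mid j$ with $p\le\sqrt x$. The Brun–Titchmarsh inequality [12] states that $\pi(x;d,a)\le2x/(\varphi(d)\log(x/d))$ for $x>d$. So their number is at most
$$\sum_{p\mid j,\ p>2}\frac{4x}{(p-1)\log x}<\frac{x}{3\log x}.$$
2. Those with $\ell\equiv1\pmod p$ for a prime $p\mid j$ with $p>\sqrt x$. There are at most two such $p$, so at most $2\sqrt x$ such $\ell$.
3. Those with $\ell-1\mid k-2b$. There are at most $2\sqrt k$ of these.

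Since $\frac9{20}-\frac13>\frac1{10}$, at least $x/(10\log x)$ primes remain. They form the required set. ∎

*Proof of Theorem A.* Suppose that $P_{k,m,\chi}\equiv0$, and put $g=\gcd(k-1,2)$. By Corollary 5, the nonzero algebraic integer $m\sigma_{g,\psi}(m)$ is divisible by every $\ell\in\mathcal L$, and hence by their product. Each of its conjugates has absolute value at most $m\sigma_2(m)<2m^3$. Taking norms gives
$$2m^3>\prod_{\ell\in\mathcal L}\ell\ge\exp\Big(\frac{c_3k}{2\log_3k}\Big)$$
for large $k$. The theorem follows with $c_1=c_3/7$. ∎

**Remark.** Apart from the factor $\log_3k$ and the value of the constant, this is the limit of these congruences. By Linnik's theorem there is a prime $m\le e^{O(k)}$ with $m\equiv-1$ modulo every $\ell\le k$. For trivial $\chi$, this $m$ satisfies $\ell\mid\sigma_{k-1-2b}(m)$ for every admissible pair.

## 5. Proof of Theorem B

Level one cusp forms lie in $S_k(N,\chi)$. By (1), $P_{k,m,\chi}\equiv0$ therefore implies $P_{k,m}\equiv0$, so we may take $N=1$. Then $P_{k,m}\equiv0$ if and only if $a_f(m)=0$ for every normalized Hecke eigenform $f$ of weight $k$. There are fewer than $k$ such forms, and none has complex multiplication.

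We use Thorner's effective Sato–Tate theorem [18, Theorem 1.1]. Write $a_f(p)=2p^{(k-1)/2}\cos\vartheta_p$ with $\vartheta_p\in[0,\pi]$. The theorem says that for every interval $I\subset[0,\pi]$ and every $x\geq 3$,
$$\#\{p\le x:\vartheta_p\in I\}=\pi(x)\left(\frac2\pi\int_I\sin^2t\,dt+O\Big(\frac{\log(k\log x)}{\sqrt{\log x}}\Big)\right),$$
with an absolute implied constant. Shrinking $I$ to $\{\pi/2\}$ and summing by parts gives, for $Y\ge3$,
$$\sum_{p>Y,\ a_f(p)=0}\frac1p\ll\frac{\log(k\log Y)}{\sqrt{\log Y}}.\tag{4}$$

Put $R=k/\log k$ and $Y=\exp\exp(4R)$. Take $\mathcal L$ from Lemma 6, and let $n=\#\mathcal L$ and $\ell_0=\min\mathcal L$. Then
$$R/\log_3k\ll n\ll R,\qquad \ell_0\gg k/\log_3k .$$
Let $m\le X$ satisfy $P_{k,m}\equiv0$. Write $m=m_1m_2$, where the prime factors of $m_1$ are at most $Y$ and those of $m_2$ exceed $Y$.

**Step 1: large prime factors.** Suppose that $a_f(m_2)=0$ for some $f$. Then there is a prime $p>Y$ dividing $m$ such that $p^2\mid m$ or $a_f(p)=0$. Summing (4) over all $f$, the number of such $m\le X$ is $O(Xk^2e^{-2R})$.

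For the remaining $m$, multiplicativity gives $a_f(m_1)=0$ for all $f$. Thus $P_{k,m_1}\equiv0$. By Corollary 5, every $\ell\in\mathcal L$ divides $m_1\sigma_1(m_1)$.

**Step 2: the squarefull part.** Write $m_1=uv$ with $u$ squarefull, $v$ squarefree and $\gcd(u,v)=1$. There are $O(\sqrt x)$ squarefull numbers up to $x$. So the number of $m\le X$ with $u>e^{4R}$ is $O(Xe^{-2R})$.

If $u\le e^{4R}$, then $\sigma_1(u)\le e^{8R}$ has $O(R/\log k)=o(n)$ prime factors in $\mathcal L$. Every other $\ell\in\mathcal L$ divides $m$ or $\prod_{p\mid v}(p+1)$. Put $h=\lceil n/3\rceil$. Then there is a subset $A\subset\mathcal L$ of size $h$ for which one of the following holds:

(i) every $\ell\in A$ divides $m$;

(ii) every $\ell\in A$ divides $p+1$ for some prime $p\le Y$ dividing $m$.

**Step 3: counting.** Fix $A$. At most $X\ell_0^{-h}$ integers $m\le X$ satisfy (i).

In case (ii), assign one such prime $p$ to each $\ell\in A$. This partitions $A$ into blocks $B$, with distinct primes $p_B\mid m$ satisfying $p_B\equiv-1$ modulo $\prod_{\ell\in B}\ell$. At most $X/\prod_Bp_B$ integers $m\le X$ are divisible by a given family of such primes.

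For $d\ge3$ there are at most three primes $p\le3d$ with $p\equiv-1\pmod d$, and each is at least $\varphi(d)$. Applying Brun–Titchmarsh and partial summation to the larger primes gives
$$\sum_{\substack{p\le Y\\ p\equiv-1\ (d)}}\frac1p\le\frac{c_4\log\log Y}{\varphi(d)}=\frac{4c_4R}{\varphi(d)} .$$
So the number of $m\le X$ satisfying (ii) is at most
$$\frac X{(\ell_0-1)^h}\sum_{\text{partitions of }A}(4c_4R)^{\#\text{blocks}}\le X\Big(\frac{4c_4R+h}{\ell_0-1}\Big)^h .$$
For the last inequality, build the partition one element at a time. Each element either starts a new block or joins one of at most $h$ existing blocks.

The fraction in parentheses is $O(\log_3k/\log k)$, so it is at most $(\log k)^{-1/2}$ for large $k$. There are at most $2^n$ choices of $A$. Hence (i) and (ii) together account for at most $2^{n+1}X(\log k)^{-n/6}$ integers. Since
$$\frac{n\log\log k}{R}\gg\frac{\log\log k}{\log_3k}\to\infty,$$
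this is at most $Xe^{-2R}$ for large $k$.

The three steps give a total of $O(Xk^2e^{-2R})$, which is at most $Xe^{-R}$ for large $k$. ∎

## 6. Proof of Theorem C

Suppose that the series with distinct indices $m_1,\dots,m_r\le M$ are linearly dependent. By (1), the functionals $f\mapsto a_f(m_i)$ are dependent on $S_k(\mathrm{SL}_2(\mathbb Z))$. This space has a basis with rational coefficients. So there is a relation $\sum\alpha_im_i^{k-1}P_{k,m_i}\equiv0$ with integers $\alpha_i$ whose greatest common divisor is 1.

Put $Z=r\log M$ and $T=1+\lceil3Z\rceil$, so that $T+r\ll Z$. Consider the integer matrix
$$A_{h,i}=m_i^{\,r-1-h}\,\sigma_{2T+2h-1}(m_i)\qquad(0\le h<r,\ 1\le i\le r).$$

**The matrix is nonsingular.** We have $A_{h,i}=m_i^{2T+r-2}\,m_i^h(1+\varepsilon_{h,i})$, where
$$0\le\varepsilon_{h,i}\le\zeta(2T-1)-1\le2^{2-2T}\le M^{-3r}.$$
If $A$ were singular, there would be real numbers $v_i$, with $\max|v_i|=|v_s|=1$ for some $s$, such that
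$$\sum_iv_im_i^h(1+\varepsilon_{h,i})=0\qquad(0\le h<r).$$
Let $W(x)=\prod_{i\ne s}(x-m_i)=\sum_hw_hx^h$. Multiplying the $h$-th equation by $w_h$ and summing gives
$$1\le|v_sW(m_s)|=\Big|\sum_{h,i}w_hv_im_i^h\varepsilon_{h,i}\Big|\le r(2M)^{r-1}M^{-3r}<1,$$
a contradiction.

Thus $\Delta=m_1\cdots m_r\det A$ is a nonzero integer. The entries of $A$ are at most $2M^{2T+2r}$, so $\log|\Delta|\ll Z^2$.

**Many primes divide $\Delta$.** Let $2(T+r)<\ell\le\sqrt{k-3}$, and suppose that $\ell\nmid m_1\cdots m_r$. For each $h$ choose $b\in[1,\ell-1]$ with $b\equiv k/2-T-h\pmod{\ell-1}$. Then
$$b(\ell+1)<\ell^2\le k-3,\qquad k-2b\equiv2T+2h\not\equiv0\pmod{\ell-1}.$$
So $(\ell,b)$ is admissible, and Proposition 3 gives
$$\sum_iA_{h,i}\,\alpha_im_i^{k/2-T-r+1}\equiv0\pmod\ell\qquad(0\le h<r).$$
The vector $(\alpha_im_i^{k/2-T-r+1})_i$ is nonzero modulo $\ell$. Hence $\ell\mid\det A$.

Every prime in $(2(T+r),\sqrt{k-3}\,]$ therefore divides $\Delta$. Chebyshev's estimates give
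$$\sqrt k\ll T+r+\log|\Delta|\ll Z^2.$$
This contradicts $Z\le c_2k^{1/4}$ if $c_2$ is small enough. ∎

## 7. Proof of Theorem D

Here we use the descent in its dual form, applying the operator (2) to an Eisenstein series.

Let $M^+_{\lambda+1/2}$ and $S^+_{\lambda+1/2}$ be Kohnen's plus spaces on $\Gamma_0(4)$. They consist of the forms whose coefficients are supported on those $n$ with $(-1)^\lambda n\equiv0,1\pmod4$. We use two published results.

- **Kohnen–Zagier [11].** The space $S^+_{\lambda+1/2}$ has a basis of eigenforms $g$ corresponding to the normalized eigenforms $f\in S_{2\lambda}(\mathrm{SL}_2(\mathbb Z))$. For fundamental $D$ with $(-1)^\lambda D>0$, the number $|a_g(|D|)|^2$ is a positive multiple of $L(f\otimes\chi_D,\lambda)$.
- **Cohen [4].** For $r\ge2$ there is $\mathcal H_r\in M^+_{r+1/2}$ whose coefficients are rational with bounded denominators. For fundamental $D$ with $(-1)^rD>0$, its $|D|$-th coefficient is $L(1-r,\chi_D)$.

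Choose $r\in\{2,3\}$ with $r\equiv\lambda\pmod2$. Fix a positive integer $C$ such that $C\mathcal H_2$ and $C\mathcal H_3$ have integer coefficients. By the functional equation, the integer
$$U=C\,|D|\,L(1-r,\chi_D)$$
is nonzero and satisfies $|U|\ll|D|^{7/2}$.

Let $5\le\ell\le\sqrt{\lambda-3}$. Choose $b\in[1,\ell-1]$ with $b\equiv(\lambda-r)/2\pmod{\ell-1}$. Then
$$\lambda=r+a(\ell-1)+b(\ell+1)$$
for some integer $a\ge0$.

Define $\Theta$ by (2), now with $E=E_{\ell-1}(4z)$. This Rankin–Cohen bracket sends holomorphic forms of half-integral weight $\kappa$ on $\Gamma_0(4)$ to cusp forms of weight $\kappa+\ell+1$ [4, §7]. It is again congruent to $\theta$ modulo $\ell$. Both $\Theta$ and multiplication by $E$ preserve the plus condition, because $E$ is a series in $q^4$ and $\ell\pm1$ is even. Hence
$$g_\ell=E^a\,\Theta^b(C\mathcal H_r)\in S^+_{\lambda+1/2},\qquad a_{g_\ell}(|D|)\equiv|D|^{b-1}U\pmod\ell .$$

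Suppose that all the central values $L(f\otimes\chi_D,\lambda)$ vanish. Then every form in $S^+_{\lambda+1/2}$ has zero $|D|$-th coefficient. Since $|D|$ divides $U$, it follows that every prime $5\le\ell\le\sqrt{\lambda-3}$ divides $U$. The prime number theorem then gives
$$\log|D|\ge\big(\tfrac27-o(1)\big)\sqrt\lambda .$$
For large $\lambda$ this contradicts $|D|\le e^{\sqrt\lambda/4}$. ∎
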